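\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[british]{babel}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\DeclareMathOperator{\wdt}{wd}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Common roots of lacunary polynomials with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in characteristic zero, the greatest common divisor of two polynomials with at most $k$ terms is a quotient of two polynomials whose number of terms is bounded in terms of $k$ alone. This rests on a form of Schinzel's conjecture on common roots which is uniform in the coefficients.

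As a consequence, over a number field the greatest common divisor can be computed in time $C(k)$ times a fixed polynomial in the length of the sparse input. In particular this solves a problem of Amoroso, Leroux and Sombra.
\end{abstract}

\maketitle

\section{Introduction}

Let $f,g$ be polynomials in one variable with at most $k$ terms each, their degrees and coefficients being arbitrary. Their greatest common divisor need not have few terms: as Schinzel observed in \cite{S02}, for coprime $a,b$ the polynomial
\begin{equation}\label{eq:schinzel}
\gcd\bigl(t^{ab}-1,\ (t^a-1)(t^b-1)\bigr)=\frac{(t^a-1)(t^b-1)}{t-1}
\end{equation}
has $2\min(a,b)$ terms. Still, the right-hand side is a short formula, and one may ask the following.

\medskip

{\bf 1.} Is there always such a formula, of a length depending only on $k$?

{\bf 2.} Can it be found quickly, when the exponents are written in binary?

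\medskip

Let us recall what is known. It is customary to write $f=F(t^a)$ and $g=G(t^a)$, where $F,G$ have bounded degree in $n$ variables and $t^a=(t^{a_1},\dots,t^{a_n})$. In 1965 Schinzel \cite{S65} conjectured that, if $F,G$ are coprime with integer coefficients and $f,g$ have a nonzero common root which is not a root of unity, then $a$ is orthogonal to a nonzero integer vector bounded in terms of $F$ and $G$. This was proved by Bombieri and Zannier \cite[Appendix]{S00}; see also \cite[Theorem 1.6]{BMZ}. Amoroso, Sombra and Zannier \cite{ASZ} removed the dependence on the coefficients when these are small compared with $a$. Recently Amoroso, Andriamandratomanana and Simon \cite{AAS} obtained an explicit bound, almost linear in the height of $F$ and $G$.

If the coefficients are free to vary, any number can be made a common root, whatever $a$ is. What we shall bound uniformly is the \emph{number} of common roots, or rather of the binomials which they form. Below, $|\cdot|$ is the maximum norm and a \emph{coset} is a translate of a subtorus of $\Gm^n$.

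\begin{thm}\label{thm:roots}
For all $n,D$ there is $B=B(n,D)$ with the following property. Let $K$ be an algebraically closed field of characteristic zero, and let $F,G\in K[x_1,\dots,x_n]$ be nonzero and coprime, of degree at most $D$. Let $a\in\Z^n$ satisfy $\mu\cdot a\neq0$ for all $\mu\in\Z^n$ with $0<|\mu|\leq B$. Then
\[
\{\xi\in K^*: F(\xi^a)=G(\xi^a)=0\}
\]
is a union of at most $B$ sets of the form $\{\xi:\xi^d=c\}$. If moreover $a$ is primitive and the variety $F=G=0$ contains no coset of positive dimension, there are at most $B$ such $\xi$.
\end{thm}

This leads to an affirmative answer to the first question.

\begin{thm}\label{thm:gcd}
For every $k$ there is $B=B(k)$ such that the following holds for any field $K$ of characteristic zero and any nonzero $f,g\in K[t]$ with at most $k$ terms each.
\begin{enumerate}
\item[(i)] Over $\overline K$ we have
\[
\gcd(f,g)=p(t)\prod_{j=1}^{r}(t^{d_j}-c_j)^{\pm1},\qquad c_j\neq 0,
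\]
where $r\leq B$, the polynomial $p$ has at most $B$ terms, and $p$ and each binomial divide $\gcd(f,g)$.
\item[(ii)] $\gcd(f,g)$ is a quotient of two polynomials in $K[t]$ with at most $B$ terms.
\item[(iii)] If no binomial $t^d-c$ with $d\geq2$ and $c\in\overline K{}^*$ divides both $f$ and $g$, then $\gcd(f,g)$ itself has at most $B$ terms.
\end{enumerate}
\end{thm}

As to the second question, Plaisted \cite{Pl} showed that detecting a common root is NP-hard when $k$ is unrestricted. For bounded $k$ and bounded coefficients, Filaseta, Granville and Schinzel \cite{FGS} computed $\gcd(f,g)$ in time quasi-linear in the logarithm of the degree, provided that one of $f,g$ has no cyclotomic factor. Without this proviso Amoroso, Leroux and Sombra \cite{ALS} computed the set of common zeros. They left open the computation of the degree of $\gcd(f,g)$ in the same time, and hence of a divisibility test; this is the first of the two problems in their introduction. When the coefficients have $L$ bits, the running time obtained in \cite{AAS} for the non-cyclotomic part involves a factor $(2L)^{(ck)^{k}}$. We shall obtain the whole greatest common divisor, with an exponent independent of $k$.

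\begin{thm}\label{thm:alg}
There is an absolute constant $c_0$ with the following property. For every $k$ and every number field $K$ there is a deterministic algorithm which, given nonzero $f,g\in K[t]$ with at most $k$ terms, with coefficients of at most $L$ bits and exponents of at most $\ell$ bits $(L,\ell\geq3)$, computes $\gcd(f,g)$ and its degree in at most
\begin{equation}\label{eq:time}
C(k,K)\,L^{c_0}\,\ell\,(\log \ell)^{c_0}
\end{equation}
bit operations. The output has the form $p(t)\prod_j r_j(t^{d_j})^{\pm1}$ with $p,r_j\in K[t]$, where the number of terms of $p$, the number of factors and the degrees of the $r_j$ are bounded in terms of $k$ and $K$.
\end{thm}

Thus coprimality, divisibility and (on taking $g=f'$) squarefreeness and the number of distinct roots are all fixed-parameter tractable in the number of terms. Our proofs use compactness and supply no numerical value for the constants, although these can in principle be computed (Remark~\ref{rem:comp}).

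Theorem~\ref{thm:roots} is a statement of the kind predicted by Zilber's conjecture \cite{Zi} for fibre powers of the family of all varieties $F=G=0$. These powers can be degenerate, so that Habegger's bounded height theorem \cite{H2} does not apply. The abelian analogue of the conjecture is the subject of the recent preprint \cite{OAI}, which separates heights into different scales and applies Vojta's method; an announcement for mixed Shimura varieties, without published proof, is reported in \cite{ZPs}. We too distinguish between one scale and two, but we use none of these results.

\subsection*{Two examples}
Take $F=x_1-2^{a_1}$ and $G=x_2-2^{a_2}$. The common roots are those of $t^d-2^d$, where $d=\gcd(a_1,a_2)$. So binomials of large degree do occur in Theorem~\ref{thm:roots}, and their roots need not be roots of unity.

Next, choose $a$ and $\xi_1,\dots,\xi_{n-1}$ at will. The polynomials of degree at most one vanishing at all the $\xi_i^a$ form a space of dimension at least two, and two independent ones are coprime. Hence $B$ must grow with $n$, and nothing can be said about the individual roots. Finally, \eqref{eq:schinzel} shows that the denominators in Theorem~\ref{thm:gcd} are needed.

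\subsection*{Organization of the paper}
\ \medskip

- In \S~\ref{sec:not} we fix the notation and state the results that we shall quote.

- In \S~\ref{sec:min} we formulate the central statement, Theorem~\ref{thm:central}, and attach to a minimal counterexample a polynomial $Q$ whose height cannot be lowered by translation.

- In \S~\ref{sec:thin} we replace $a$ by short vectors, and show that the counterexample satisfies an equation of negligible width.

- In \S~\ref{sec:two} we use this equation to lower the height of $Q$, a contradiction.

- In \S~\ref{sec:gcd} we deduce Theorems~\ref{thm:roots} and~\ref{thm:gcd}, and in \S~\ref{sec:alg} Theorem~\ref{thm:alg}.

\section{Terminology and notation}\label{sec:not}

We denote by $h$ the absolute logarithmic Weil height. The height of a nonzero polynomial or linear form is the projective height of its coefficients, and for $x\in\Gm^n$ we put $h(x)=h(1:x)$. We shall use Gelfond's inequality \cite[\S 1.6]{BG}: if $P$ divides $F$, then $h(P)\leq h(F)+C$, where $C$ depends only on the degree of $F$ and the number of variables. Divisibility on a torus refers to the ring of Laurent polynomials.

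Given $a\in\Z^n$, the \emph{width} of a finite set $S\subseteq\Z^n$ is
\[
\wdt(S)=\max_{m\in S}m\cdot a-\min_{m\in S}m\cdot a .
\]
We put $\wdt(F)=\wdt(\supp F)$, so that $\wdt(FG)=\wdt(F)+\wdt(G)$. Note that the projective point $(\xi^{m\cdot a})_{m\in S}$ has height $\wdt(S)h(\xi)$.

For $0\neq w\in\Z^n$ we let $\Gamma_w$ be the subtorus $\{t^w\}$, and we call $F$ \emph{$w$-homogeneous} if $m\cdot w$ is constant on $\supp F$.

\subsection{Known results}
The first one is a weak form of a theorem of Amoroso and Viada \cite[Theorem 1.2]{AV}.

\begin{lemma}\label{lem:AV}
For every $n$ there is $\kappa>0$ with the following property. If $0\neq F\in\Qb[x_1,\dots,x_n]$ has degree at most $D$, where $D\geq3$, then the zeros $x\in\Gm^n$ of $F$ with
\[
h(x)\leq \bigl(\kappa D(\log D)^\kappa\bigr)^{-1}
\]
lie in a union of sets $\{x^\mu=\gamma\}$ with $\mu\neq0$. The number of these sets and the $|\mu|$ are bounded in terms of $n$ and $D$.
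\end{lemma}

\begin{lemma}\label{lem:siegel}
Let $W\subseteq\Qb^N$ be a subspace of dimension at least $N/2$, defined by linear forms of height at most $\eta$. Then $W$ contains a nonzero vector of projective height at most $\eta+\log N+1$.
\end{lemma}

Indeed, the absolute Siegel lemma deduced from \cite{Zh} in \cite[Lemme 4.7]{DP} gives a vector of height at most $h(W)/\dim W+\frac12\log\dim W+1$, where $h(W)$ is the Schmidt height. By duality and Hadamard's inequality, $h(W)\leq(N-\dim W)(\eta+\frac12\log N)$.

\begin{lemma}[Waldschmidt \cite{Wa}, Skoda \cite{Sk}]\label{lem:WS}
If a nonzero polynomial of degree $D$ in $n$ variables vanishes to order at least $T\geq1$ on a finite subset of $\Qb^n$, then this set lies on a hypersurface of degree at most $nD/T$.
\end{lemma}

The last one is the gap principle of Lenstra \cite{Le1}.

\begin{lemma}\label{lem:gap}
Let $q=q_1+q_2\in\Qb[t^{\pm1}]$ have $s$ terms, the exponents of $q_1$ being at most $e$ and those of $q_2$ at least $e+\gamma$, with $\gamma>0$. If $q(\xi)=0$ and $q_1(\xi)\neq0$, then $\gamma h(\xi)\leq h(q)+\log s$.
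\end{lemma}

\begin{proof}
Apply the product formula to $\xi^{-e}q_1(\xi)=-\xi^{-e}q_2(\xi)$, estimating the left side at the places where $|\xi|_v\geq1$ and the right side at the others.
\end{proof}

\subsection{Ultrapowers}
Fix a non-principal ultrafilter on $\N$, and let ${}^*\Z$, ${}^*\R$ and $\Omega$ be the ultrapowers of $\Z$, $\R$ and $\Qb$. Then $\Omega$ is an algebraically closed field, with a height taking values in ${}^*\R$, and $\xi^e$ is defined for $\xi\in\Omega^*$ and $e\in{}^*\Z$. Ordinary numbers are called \emph{standard}. We write $u\ll v$ if $|u|\leq Cv$ for some standard $C$, and $u=o(v)$ if $|u|\leq\epsilon v$ for every standard $\epsilon>0$. A number is \emph{infinite} if it is not $\ll1$.

Polynomials and varieties over $\Omega$ are meant in the usual sense, so they have standard degree. An \emph{internal} polynomial is the class of a sequence of polynomials over $\Qb$, and may have infinite degree; internal sets are defined likewise. By \L o\'s's theorem the above lemmas hold for internal objects. We shall also use \emph{saturation}: countably many internal sets with the finite intersection property have a common element.

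We call $a\in{}^*\Z^n$ \emph{free} if $\mu\cdot a\neq0$ for every nonzero $\mu\in\Z^n$, and we put $\Gamma_a=\{\xi^a:\xi\in\Omega^*\}$.

\section{A minimal counterexample}\label{sec:min}

All our results will follow from the next statement.

\begin{thm}\label{thm:central}
Let $a\in{}^*\Z^n$ be free, and let $V\subseteq\Gm^n$ be an irreducible closed subvariety over $\Omega$, of codimension at least two. If $V\cap\Gamma_a$ is Zariski dense in $V$, then $V$ is a coset.
\end{thm}

Until the end of Section~\ref{sec:two} we let $(V,a)$ be a counterexample with $n$ minimal.

\begin{lemma}\label{lem:monomial}
No monomial $x^\mu$ with $\mu\neq0$ is constant on $V$.
\end{lemma}

\begin{proof}
Otherwise, after a translation by a point of $V\cap\Gamma_a$, the variety has a dense set of points $\xi^a$ with $\xi^{\mu\cdot a}=1$. Since $\mu\cdot a\neq0$, they have height zero. But an irreducible variety with a dense set of points of height zero is a coset. Indeed, if it is not the whole torus, Lemma~\ref{lem:AV} places it in a translate of a proper subtorus; we then translate by one of the points and use induction on the dimension of the torus.
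\end{proof}

\subsection{The equations $P_w$}
Let $0\neq w\in\Z^n$. The quotient map $\Gm^n\to\Gm^n/\Gamma_w\cong\Gm^{n-1}$ sends $\Gamma_a$ onto $\Gamma_{\tilde a}$ for a free vector $\tilde a$. By Lemma~\ref{lem:monomial} the closure of the image of $V$ is not a proper coset, so by minimality it has codimension at most one. Therefore $\dim V=n-2$, and the closure $V_w$ of $V\Gamma_w$ is an irreducible hypersurface. We let $P_w$ be an irreducible equation of $V_w$. It is $w$-homogeneous, and
\begin{equation}\label{eq:div}
\text{$P_w$ divides every $w$-homogeneous polynomial vanishing on $V$.}
\end{equation}
In particular, on comparing Newton polytopes,
\begin{equation}\label{eq:unique}
\text{if $F$ vanishes on $V$ and $\supp F\subseteq\supp P_w$, then $F\in\Omega P_w$.}
\end{equation}

\begin{lemma}\label{lem:wide}
For some vector $e_j$ of the standard basis, $\wdt(P_{e_j})\gg|a|$.
\end{lemma}

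\begin{proof}
The lattice $\{m\in\Z^n:m\cdot a=o(|a|)\}$ is saturated and is not $\Z^n$, so it is orthogonal to some nonzero $w\in\Z^n$. If $\wdt(P_{e_j})=o(|a|)$, then $P_{e_j}$ is $w$-homogeneous, and $V_{e_j}=V_w$ by \eqref{eq:div}. If this held for all $j$, the hypersurface $V_w$ would be invariant under all of $\Gm^n$.
\end{proof}

We may suppose that $j=n$. Then $Q=P_{e_n}$ may be taken to be a polynomial in $y=(x_1,\dots,x_{n-1})$, and the hypersurface $Y=\{Q=0\}\subseteq\Gm^{n-1}$ is the closure of the projection of $V$. Put $b=(a_1,\dots,a_{n-1})$.

The internal set of the heights $h(Q(\alpha^by))$, $\alpha\in\Omega^*$, has an infimum. Translating $V$ by a point of $\Gamma_a$, we may assume that $h(Q)$ exceeds it by at most $1$. Setting $H=h(Q)+1$, we then have
\begin{equation}\label{eq:minimal}
h\bigl(Q(\alpha^by)\bigr)\geq H-2\qquad\text{for all }\alpha\in\Omega^*.
\end{equation}

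\subsection{Generic points}
Let $K_0\subseteq\Omega$ be a countable algebraically closed field of definition for $V$; we take all the $P_w$ with coefficients in $K_0$. By density and saturation we can choose successively $\xi_1,\xi_2,\ldots\in\Omega^*$ so that $x^{(i)}=\xi_i^a$ is a generic point of $V$ over $K_0(x^{(1)},\dots,x^{(i-1)})$. We put $y^{(i)}=\xi_i^b$.

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item[(i)] A Laurent polynomial over $\Omega$ which does not vanish on $V$ vanishes at only finitely many $x^{(i)}$, and at none if its coefficients lie in $K_0$.
\item[(ii)] We have $|a|\,h(\xi_i)\ll H$, uniformly in $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If the coefficients have transcendence degree $\tau$ over $K_0$ and the polynomial vanishes at $r$ of the points, then $r\dim V\leq\tau+r(\dim V-1)$. Hence $r\leq\tau$.

(ii) Let $s$ be the number of terms of $Q$. Since $a$ is free, $Q(t^b)$ has $s$ distinct exponents, and two consecutive ones differ by at least $\wdt(Q)/s\gg|a|$. By \eqref{eq:unique} and (i), no proper nonempty subsum of $Q(\xi_i^b)$ vanishes. Now apply Lemma~\ref{lem:gap}.
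\end{proof}

\section{Equations of small width}\label{sec:thin}

In this section we replace $a$ by a short vector $w$ and group the monomials according to the value of $m\cdot w$. Such a replacement occurs in the proof of Bombieri and Zannier, and such a grouping is used for roots of unity, with varying coefficients, in \cite[\S 5]{DVZ}.

\begin{lemma}\label{lem:level}
There is a standard integer $C_0$ such that for every nonzero $w\in\Z^n$ there is a nonempty set $S_w\subseteq\{0,\dots,C_0|w|\}^n$ with the following properties: $m\cdot w$ is constant on $S_w$, and the polynomials supported on $S_w$ which vanish on $V$ form a space of dimension at least $\#S_w/2$. In particular, we may take $P_w$ to be a polynomial of degree at most $nC_0|w|$.
\end{lemma}

\begin{proof}
The monomials with exponents in $\{0,\dots,R\}^n$ span on $V$ a space of dimension at most $C_1(R+1)^{n-2}$, for an integer $C_1$ depending only on $V$. On these exponents $m\cdot w$ takes at most $n|w|(R+1)$ values, so one value is taken at least $(R+1)^{n-1}/(n|w|)$ times. It suffices to choose $R=2nC_1|w|$. The last assertion follows from \eqref{eq:div}.
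\end{proof}

\subsection{The case of bounded height}
Here we combine Dirichlet's theorem with a lower bound of Bogomolov type, as Habegger does for curves in \cite{H1}.

\begin{prop}\label{prop:infinite}
The number $H$ is infinite.
\end{prop}

\begin{proof}
Suppose that $H\ll1$. Choose $j_0$ with $|a_{j_0}|=|a|$, and let $\Theta$ be a large standard integer; the constants below do not depend on it. By Dirichlet's theorem there is $w\in\Z^n$ such that $q=w_{j_0}$ satisfies $1\leq q\leq\Theta^n$ and
\[
|w_j-qa_j/a_{j_0}|\leq 1/\Theta\qquad\text{for all }j.
\]
In particular $|w|=q$. Let $\tau_i^q=\xi_i^{a_{j_0}}$ and $v^{(i)}=x^{(i)}\tau_i^{-w}$. This is a zero of $P_w$ whose $j_0$-th coordinate is $1$, and its $j$-th coordinate has height
\[
|a_j-w_ja_{j_0}/q|\,h(\xi_i)\leq\frac{|a|h(\xi_i)}{q\Theta}\ll\frac1{q\Theta}.
\]
Since $P_w$ is $w$-homogeneous and $w_{j_0}\neq0$, setting $x_{j_0}=1$ in $P_w$ gives a nonzero polynomial in $n-1$ variables, of degree $\ll q$. As $\log q\ll\log\Theta$, for large $\Theta$ Lemma~\ref{lem:AV} applies to this polynomial and to all the $v^{(i)}$.

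Hence there is $\mu\neq0$, with $\mu_{j_0}=0$, such that $(v^{(i)})^\mu$ takes the same value for infinitely many $i$. Taking $q$-th powers, the same is true of $(x^{(i)})^{\mu'}$, where $\mu'=q\mu-(\mu\cdot w)e_{j_0}\neq0$. This contradicts Lemmas~\ref{lem:generic}(i) and~\ref{lem:monomial}.
\end{proof}

\subsection{The case of a single scale}

\begin{prop}\label{prop:thin}
There is $w$ such that $\wdt(P_w)=o(|a|)$.
\end{prop}

\begin{proof}
Suppose not. Let $\omega\in\R^n$ be the standard part of $a/|a|$. For a standard $\delta\in(0,\frac12)$ let $\mathcal W_\delta$ be the set of nonzero $w\in\Z^n$ at distance at most $\delta$ from $\R\omega$. By Dirichlet's theorem it contains vectors arbitrarily close to this line, so its real span contains $\omega$. The constants implied by $\ll$ will not depend on $\delta$.

We first claim that
\begin{equation}\label{eq:smallP}
h\bigl(P_w(x^{(1)}x)\bigr)\ll\delta H\qquad\text{for }w\in\mathcal W_\delta .
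\end{equation}
Write $w=\lambda\omega+e$ with $|e|\leq\delta$, so that $|\lambda|\geq|w|/2$. A difference $\mu$ of two elements of $S_w$ satisfies $\mu\cdot w=0$ and $|\mu|\leq C_0|w|$, whence $|\mu\cdot\omega|\leq2nC_0\delta$. Thus $\wdt(S_w)\ll\delta|a|$. Among the polynomials $F$ supported on $S_w$, those vanishing on $V$ are defined by the linear forms $F\mapsto F(x^{(i)})$, which have height $\wdt(S_w)h(\xi_i)\ll\delta H$. Lemma~\ref{lem:siegel} gives such an $F\neq0$ with $h(F)\ll\delta H$; here additive constants depending on $w$ are absorbed because $H$ is infinite. Then also $h(F(x^{(1)}x))\ll\delta H$, and \eqref{eq:smallP} follows from \eqref{eq:div} and Gelfond's inequality.

Next we choose two equations which meet transversally. For $v\in\Z^n$ put $\partial_v=\sum v_jx_j\,\partial/\partial x_j$. By \eqref{eq:unique} and Lemma~\ref{lem:generic}(i), $\partial_vP_w$ vanishes at $x^{(1)}$ if and only if $m\cdot v$ is constant on $\supp P_w$. In particular every $P_w$ has nonzero differential at $x^{(1)}$. Fix $w\in\mathcal W_\delta$. If $P_w$ were $w'$-homogeneous for all $w'\in\mathcal W_\delta$, then $m\cdot\omega$ would be constant on its support, and its width would be $o(|a|)$. So there is $w'\in\mathcal W_\delta$ with $\partial_{w'}P_w(x^{(1)})\neq0$, whereas $\partial_{w'}P_{w'}(x^{(1)})=0$. The two differentials are therefore independent. As $V$ has codimension two, the series
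\[
p(z)=P_w(x^{(1)}e^z),\qquad p'(z)=P_{w'}(x^{(1)}e^z)
\]
generate the ideal $J$ of $V$ in the completed local ring $\Omega[[z_1,\dots,z_n]]$ at $x^{(1)}$.

Let $\mathfrak m$ be the maximal ideal of this ring, and let $\mathcal L_N$ be the space of polynomials $G$ supported on $\supp Q$ such that $G(e^z)\in J+\mathfrak m^N$. By Krull's intersection theorem and \eqref{eq:unique}, these spaces decrease to the line spanned by $Q(y^{(1)}y)$. Fix a standard $N$ for which $\mathcal L_N$ is this line. Note that $N$ does not depend on $\delta$.

The congruence $G(e^z)\equiv up+u'p'\pmod{\mathfrak m^N}$ is a homogeneous linear system in the coefficients of $G,u,u'$, of size independent of $\delta$. If we scale $P_w(x^{(1)}x)$ and $P_{w'}(x^{(1)}x)$ to have a coefficient equal to $1$, its entries have height $\ll\delta H$ by \eqref{eq:smallP}. By Cramer's rule the solutions have a basis of height $\ll\delta H$, and one member of this basis has $G\neq0$. Hence $h(Q(\xi_1^by))\ll\delta H$, which contradicts \eqref{eq:minimal} for small $\delta$.
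\end{proof}

\section{The case of two scales}\label{sec:two}

Let $P=P_w$ be as in Proposition~\ref{prop:thin}, and put
\[
A=\wdt(P)\geq 1,\qquad M=\lceil |a|/A\rceil,
\]
so that $M$ is infinite. We shall argue by Thue's method, with an auxiliary polynomial whose degrees in two groups of variables have ratio $M$. A related use of Thue's method, for large powers of points on a fixed curve, is in \cite{AMZ}.

Take a basis $\lambda_1,\dots,\lambda_\nu$ of the saturation of the lattice generated by the differences of $\supp P$, and put $u_l=x^{\lambda_l}$ and $a'_l=\lambda_l\cdot a$. Then $a'$ is free and $|a'|\ll A$. After multiplication by a monomial, $P$ is an irreducible polynomial in $u=(u_1,\dots,u_\nu)$ involving every variable. It defines a hypersurface $X\subseteq\Gm^\nu$. Since the $\lambda_l$ are orthogonal to $w$, the map $x\mapsto u$ sends $V$ dominantly to $X$. Hence the points $u^{(i)}=\xi_i^{a'}$ are generic on $X$ over $K_0$, and $\nu\geq2$ by Lemma~\ref{lem:monomial}.

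\begin{lemma}\label{lem:low}
We have $M\ll H$, $h(P)\ll H/M$, and $h(u^{(i)})\ll H/M$ uniformly in $i$.
\end{lemma}

\begin{proof}
The last bound follows from Lemma~\ref{lem:generic}(ii). If $H=o(M)$, Lemma~\ref{lem:AV} applies to all the $u^{(i)}$, and some nontrivial monomial takes the same value at infinitely many $x^{(i)}$, which is impossible. So $H/M\gg1$. Finally, by \eqref{eq:unique}, $P$ is determined up to a scalar by its support and its vanishing at finitely many $u^{(i)}$, and Cramer's rule bounds $h(P)$.
\end{proof}

From now on we treat $u$ and $y$ as independent variables and work on $X\times Y$. Let $R\geq1$ be a standard integer, let $\sigma\in(0,\frac12)$ be standard, and put
\[
\mathcal B=\{0,\dots,RM\}^\nu\times\{0,\dots,R\}^{n-1},\qquad T=\lceil\sigma M\rceil .
\]

\subsection{A zero estimate}

\begin{lemma}\label{lem:zero}
Let $F(u,y)$ be an internal polynomial supported on $\mathcal B$. Suppose that for every $i\in\N$ the function $F(u,y^{(i)})$ on $X$ vanishes to order at least $T$ at $u^{(i)}$. Then $F$ vanishes on $X\times Y$.
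\end{lemma}

\begin{proof}
Suppose not. On $X\times Y$ we may write $F=\sum_{j=1}^sf_j(u)g_j(y)$, where $s\geq 1$ is standard, the $f_j$ have degree $\ll M$ and are linearly independent on $X$, and the $g_j$ have standard degree and are linearly independent on $Y$.

For this proof only, we make a linear change of the coordinates $u$ over $\Q$ after which $P$ is, up to a scalar, monic in $u_\nu$. The projection $\pi$ of $X$ to the first $\nu-1$ coordinates is then dominant, and \'etale at the generic points $u^{(i)}$. The operators
\[
D_l=\frac{\partial P}{\partial u_\nu}\frac{\partial}{\partial u_l}-\frac{\partial P}{\partial u_l}\frac{\partial}{\partial u_\nu}\qquad(l<\nu)
\]
form a basis of the derivations of the function field of $X$. By the generalized Wronskian criterion there are operators $\Theta_1,\dots,\Theta_s$, each a product of fewer than $s$ of the $D_l$, such that $\Delta=\det(\Theta_{j'}f_j)$ does not vanish on $X$. This is an internal polynomial of degree $\ll M$.

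By Lemma~\ref{lem:generic}(i) we have $g_1(y^{(i)})\neq0$ for all large $i$. For these $i$, replacing $f_1$ by $F(u,y^{(i)})$ multiplies $\Delta|_X$ by a nonzero constant, so $\Delta|_X$ has order at least $T-s$ at $u^{(i)}$. The resultant of $P$ and $\Delta$ with respect to $u_\nu$ is nonzero, has degree $\ll M$, and lies in the ideal $(P,\Delta)$. It therefore vanishes at these points $\pi(u^{(i)})$ to order at least $T-s\geq\sigma M/2$.

By Lemma~\ref{lem:WS} there is a standard $D$ such that any finitely many of these points lie on a hypersurface of degree at most $D$. Since the polynomials of degree at most $D$ form a finite-dimensional space, one such hypersurface contains them all. This contradicts Lemma~\ref{lem:generic}(i).
\end{proof}

\subsection{Heights of Taylor coefficients}
Since $\partial P/\partial u_\nu$ does not vanish at $u^{(i)}$, the hypersurface $X$ has at this point a formal parametrization
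\[
u=u^{(i)}\varphi_i(z),\qquad\varphi_i(z)=\bigl(1+z_1,\dots,1+z_{\nu-1},1+\psi_i(z)\bigr),\qquad\psi_i(0)=0.
\]

\begin{lemma}\label{lem:jets}
Let $z^\beta$ be a monomial of degree less than $T$. The coefficients of $z^\beta$ in the series $\varphi_i^m$, for $m\in\{0,\dots,RM\}^\nu$, form together with $1$ a vector of height $\ll\sigma\log(1/\sigma)H$. The implied constant does not depend on $i,\beta,\sigma$.
\end{lemma}

\begin{proof}
After scaling, the equation $P(u^{(i)}(1+z))=0$ in $z_1,\dots,z_\nu$ reads
\[
z_\nu=\sum_{\gamma\neq0,e_\nu}c_\gamma z^\gamma ,
\]
where $(1:(c_\gamma)_\gamma)$ has height $\ll H/M$ by Lemma~\ref{lem:low}. We argue in each coordinate of the ultrapower, where the $c_\gamma$ lie in a number field.

For a place $v$ put $\rho_v=\epsilon_v/\max(1,\max_\gamma|c_\gamma|_v)$. Here $\epsilon_v=1$ if $v$ is finite, and otherwise $\epsilon_v$ is a small constant depending only on $\nu$ and $\deg P$. Rescale $z_\nu$ by $\rho_v$ and the other variables by $\rho_v^2$. The equation keeps its shape, and all the coefficients on the right become at most $\epsilon_v$ in absolute value. If $v$ is finite, its formal solution has integral coefficients. If $v$ is archimedean, the contraction principle gives a holomorphic solution bounded by $1$ on the unit polydisc.

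For finite $v$, the coefficient of $z^\beta$ in $\varphi_i^m$ is therefore at most $\rho_v^{-2T}$. For archimedean $v$ we have $|\psi_i|\leq1$ on the polydisc of radius $\rho_v^2$, so $|\psi_i|\leq\sigma$ on the polydisc of radius $\sigma\rho_v^2$, by Schwarz's lemma. On the latter $|\varphi_i^m|\leq e^{\sigma\nu RM}$, and Cauchy's inequality bounds the coefficient by $e^{\sigma\nu RM}(\sigma\rho_v^2)^{-T}$. Summing over the places, the height is
\[
\ll\sigma M+T\log(1/\sigma)+TH/M\ll\sigma\log(1/\sigma)H,
\]
because $T\leq2\sigma M$ and $M\ll H$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:central}}
For $(m,m')\in\mathcal B$ the numbers $m\cdot a'+m'\cdot b$ lie in an interval of length $\ll RMA$. Hence there is an internal set $S\subseteq\mathcal B$, with
\[
\#S\gg(RM)^{\nu-1}R^{n-1},
\]
on which any two of these numbers differ by \emph{less than $A$}. On the other hand the monomials with exponents in $\mathcal B$ span on $X\times Y$ a space of dimension $\ll(RM)^{\nu-1}R^{n-2}$. These constants do not depend on $R$. We fix a standard $R$ so large that the space $W$ of internal polynomials supported on $S$ and vanishing on $X\times Y$ has dimension at least $\#S/2$.

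By Lemma~\ref{lem:zero}, $W$ is defined by the vanishing of the coefficients of degree less than $T$ in the series $F(u^{(i)}\varphi_i(z),y^{(i)})$, $i\in\N$. By saturation finitely many $i$ suffice. Each condition is a linear form in $F$, whose entry at $(m,m')$ is $\xi_i^{m\cdot a'+m'\cdot b}$ times a coefficient of $\varphi_i^m$. By Lemma~\ref{lem:jets} its height is
\[
\ll Ah(\xi_i)+\sigma\log(1/\sigma)H\ll\sigma\log(1/\sigma)H,
\]
since $Ah(\xi_i)\ll H/M=o(H)$. Also $\log\#S\ll\log M=o(H)$. So Lemma~\ref{lem:siegel} yields a nonzero $F\in W$ with
\begin{equation}\label{eq:aux}
h(F)\ll\sigma\log(1/\sigma)H .
\end{equation}

Write $F=\sum F_{m'}(u)y^{m'}$ and fix $m'$ with $F_{m'}\neq0$. The width of $F_{m'}$ with respect to $a'$ is less than $A=\wdt(P)$, so $P$ does not divide it. Hence $P(vt^{a'})$ and $F_{m'}(vt^{a'})$ are coprime internal Laurent polynomials in $v_1,\dots,v_\nu,t$, and the ideal they generate contains a nonzero element not involving $t$. Torsion points being Zariski dense, there is an internal torsion point $\zeta$ at which this element does not vanish. Then $P(\zeta t^{a'})$ and $F_{m'}(\zeta t^{a'})$ have no common root in $\Omega^*$.

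As $a'$ is free, $P(\zeta t^{a'})$ has height $h(P)$, a standard number of terms, and exactly $A$ nonzero roots counted with multiplicity. The usual bound for the Mahler measure shows that the sum of their heights is at most $h(P)+O(1)$. So one of them, say $\alpha$, satisfies $Ah(\alpha)\ll H/M$. Consider
\[
G(y)=F(\zeta\alpha^{a'},\alpha^by).
\]
This polynomial is nonzero and has standard degree. By the choice of $S$ and \eqref{eq:aux},
\[
h(G)\leq h(F)+Ah(\alpha)+\log\#S\ll\sigma\log(1/\sigma)H .
\]
Since $\zeta\alpha^{a'}\in X$ and $F$ vanishes on $X\times Y$, the polynomial $Q(\alpha^by)$ divides $G$. Gelfond's inequality gives $h(Q(\alpha^by))\ll\sigma\log(1/\sigma)H$, with a constant independent of $\sigma$. As $H$ is infinite, this contradicts \eqref{eq:minimal} for small $\sigma$, and Theorem~\ref{thm:central} is proved. \qed

\section{The structure of the greatest common divisor}\label{sec:gcd}

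We call $\{\xi:\xi^d=c\}$, where $d>0$ and $c\neq0$, a \emph{binomial set}. It determines $d$ and $c$, and the intersection of two binomial sets is empty or binomial.

\begin{lemma}\label{lem:binomial}
Let $a\in{}^*\Z^n$ be free and let $Z\subseteq\Gm^n$ be closed, of codimension at least two. Then the irreducible components of the Zariski closure of $Z\cap\Gamma_a$ are cosets. Their preimages under $\xi\mapsto\xi^a$ are binomial sets, in which $d$ is the greatest common divisor of finitely many nonzero numbers $\mu\cdot a$ with $\mu\in\Z^n$.
\end{lemma}

\begin{proof}
The first assertion is Theorem~\ref{thm:central}. If a component contains $\xi_0^a$ and is a translate of the subtorus $x^{\mu_1}=\dots=x^{\mu_r}=1$, its preimage is $\{\xi^d=\xi_0^d\}$ with $d=\gcd_l(\mu_l\cdot a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
In the last assertion we shall only assume that the variety contains no translate of a $\Gamma_w$ with $0<|w|\leq B$. For fixed $a$ and $B\geq D$ the theorem is then a first-order statement about $K$, because the degrees of the binomials are bounded in terms of $a$ and $D$. So it suffices to take $K=\Qb$.

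Suppose that there is a counterexample for each $B\in\N$, and take their ultraproduct. We obtain coprime $F,G$ over $\Omega$ and a free vector $a$. By Lemma~\ref{lem:binomial} the common roots form a finite union of binomial sets. Under the additional hypotheses the cosets are points and each preimage is a single point. By \L o\'s's theorem the same holds, with a fixed number of sets, for infinitely many of the counterexamples, which is absurd.
\end{proof}

To remove the hypothesis on $a$ we change variables, as in \cite{FGS}. Let $f,g\in\Qb[t]$ be nonconstant, with at most $k$ terms each, and let $E$ be the set of their exponents. A \emph{lift of size $B$} consists of $n\leq2k$, of vectors $m_e\in\Z^n$ $(e\in E)$ which generate $\Z^n$ and satisfy $|m_e|\leq B$, and of $a\in\Z^n$ such that $m_e\cdot a=e$ for all $e\in E$.

Replacing $t^e$ by $x^{m_e}$ we get Laurent polynomials $F,G$ with $F(t^a)=f$ and $G(t^a)=g$. Put
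\[
U=\gcd(F,G),\qquad f_1=(F/U)(t^a),\qquad g_1=(G/U)(t^a),
\]
and let $Z_j$ be the set of nonzero roots having multiplicity at least $j$ in both $f_1$ and $g_1$. Up to a monomial factor,
\begin{equation}\label{eq:gcd}
\gcd(f,g)=U(t^a)\prod_{j\geq1}\prod_{\xi\in Z_j}(t-\xi).
\end{equation}
Finally, let $\mathcal D$ be the set of greatest common divisors of nonempty families of nonzero integers $\mu\cdot a$ with $|\mu|\leq B$.

\begin{prop}\label{prop:lift}
For every $k$ there is $B$ with the following property. If $f,g$ as above have coefficients in a field $K\subseteq\Qb$, they have a lift of size $B$ such that $Z_j$ is empty for $j>B$, and each $Z_j$ is a union of at most $B$ sets $\{\xi^d=c\}$ with $d\in\mathcal D$ and $[K(c):K]\leq B$.
\end{prop}

\begin{proof}
Otherwise take an ultraproduct of counterexamples $(K_B,f_B,g_B)$. The finite set $E\subseteq{}^*\Z$ generates a free abelian group. A basis $a_1,\dots,a_n$ of it is a free vector, and gives a lift of standard size.

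Let $\theta=t\,d/dt$. A number $\xi\neq0$ lies in $Z_j$ if and only if $\theta^lf_1$ and $\theta^lg_1$ vanish at $\xi$ for all $l<j$. By a Vandermonde determinant, $Z_j$ is empty once $j$ reaches the number of terms of $f_1$, which is standard. For smaller $j$ the conditions say that $\xi^a$ lies in a closed subset, defined over $\Omega$, of the variety $F/U=G/U=0$. This has codimension at least two, so Lemma~\ref{lem:binomial} writes $Z_j$ as a finite union of sets $\{\xi^d=c\}$, with $d$ of the required form.

Any sequence of automorphisms of $\Qb$ over $K_B$ induces an automorphism of $\Omega$ which preserves $Z_j$ and commutes with $\xi\mapsto\xi^a$. It therefore permutes the components in Lemma~\ref{lem:binomial}, and hence the binomial sets. So each $c=(c_B)$ has a finite orbit, which means that $[K_B(c_B):K_B]$ is bounded on a set in the ultrafilter. By \L o\'s's theorem, infinitely many of the $(K_B,f_B,g_B)$ satisfy the conclusion with one and the same constant, a contradiction.
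\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gcd}]
We may assume $f,g$ nonconstant. For fixed exponents, (i) is a first-order statement about $\overline K$, so we may prove it over $\Qb$. Use \eqref{eq:gcd} with the lift of Proposition~\ref{prop:lift}. The number of terms of $U$ is bounded, since $U$ divides $F$. By inclusion and exclusion, $\prod_{\xi\in Z_j}(t-\xi)$ is a product of fewer than $2^B$ factors $(t^d-c)^{\pm1}$, each with its roots in $Z_j$. This gives (i), with a larger constant.

By (i) there is an identity $p_2\gcd(f,g)=p_1$, where $p_1,p_2\in\overline K[t]$ are nonzero and have boundedly many terms. Once the supports are fixed this is a homogeneous linear system over $K$. So it has a nonzero solution over $K$, proving (ii). In case (iii) all the $d_j$ equal $1$, so that $\gcd(f,g)/p$ is a polynomial of degree at most $r$.
\end{proof}

\begin{rem}\label{rem:comp}
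A constant $B$ for Proposition~\ref{prop:lift} can be computed from $k$, by a standard argument from logic. Let $\mathsf T$ be Zermelo set theory with choice, together with the finitely many results that we have quoted. This theory is recursively axiomatized, and true in $V_{\omega+\omega}$. Of the ultrapower we have used only saturation and the validity, for internal objects, of theorems of $\mathsf T$. Hence the proof applies in every $\aleph_1$-saturated model of $\mathsf T$. By the compactness and completeness theorems, $\mathsf T$ proves the proposition for the given $k$ and some specific $B$, which a search through proofs will find. This gives no useful estimate for $B$.
\end{rem}

\section{The algorithm}\label{sec:alg}

We fix $k$, a number field $K$ with a basis over $\Q$, and the integer $B$ of Proposition~\ref{prop:lift}. Implied constants may depend on these, and \emph{quickly} means within a bound of the shape \eqref{eq:time}. We use the quasi-linear algorithms for products, quotients and greatest common divisors of integers.

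The point is that Proposition~\ref{prop:lift} reduces everything to factors of bounded degree. These are found by Lenstra's method \cite{Le1}, which we recall in order to control the dependence on $\ell$.

\begin{lemma}\label{lem:small}
Fix $s$ and $D$. Let $0\neq q\in K[t^{\pm1}]$ have at most $s$ terms, with coefficients of $O(L)$ bits and exponents of $O(\ell)$ bits. Then $q$ has $O(1)$ monic irreducible factors $r\neq t$ of degree at most $D$. They have coefficients of $O(L)$ bits, and they can be found quickly, together with their multiplicities.
\end{lemma}

\begin{proof}
That their number is bounded in terms of $s$, $D$ and $[K:\Q]$ is proved in \cite{Le2}. By Lemma~\ref{lem:gap}, with $q_1$ a single term, every root has height $O(L)$.

A root of such an $r$ is either one of $O(1)$ roots of unity or, by the theorems of Northcott and Kronecker, has height at least a constant $\epsilon>0$. Cut $q$ into blocks at all the gaps longer than $(h(q)+\log s)/\epsilon$, using an upper bound $O(L)$ for $h(q)$. By Lemma~\ref{lem:gap}, a number of the second kind is a root of $q$ if and only if it is a root of every block. A block is a monomial times a polynomial of degree $O(L)$, which can be factored in polynomial time \cite{LeA}. We thus obtain $O(L)$ candidates for $r$.

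For each candidate, with root $c$, the multiplicity is the least $l<s$ such that $(\theta^lq)(c)\neq0$. The coefficients of $\theta^lq$ have $O(L+\ell)$ bits. If $c$ is a root of unity, we reduce the exponents modulo its order and evaluate. Otherwise we cut $\theta^lq$ as before into blocks, now of degree $O(L+\ell)$, and evaluate each block by repeated squaring. This takes $O(\log(L+\ell))$ operations in $K(c)$ on numbers of $O(L(L+\ell))$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We may assume $f,g$ nonconstant, and we work up to monomial factors, since the power of $t$ in $\gcd(f,g)$ is evident. There are $O(1)$ choices for the vectors $m_e$ of a lift of size $B$. Each determines at most one vector $a$, of $O(\ell)$ bits. For each lift we proceed as follows.

\medskip

{\bf Step 1.} Compute $U$, $f_1$, $g_1$ and $\mathcal D$. As $F$ and $G$ have bounded degree in a bounded number of variables, this takes $O(1)$ operations on elements of $K$ of $O(L)$ bits and on integers of $O(\ell)$ bits.

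{\bf Step 2.} For each $d\in\mathcal D$, write $f_1=\sum_\rho t^\rho f_{1,\rho}(t^d)$, where $\rho$ runs over the residues modulo $d$ which occur, and do the same for $g_1$. A power $r(t^d)^j$ divides $f_1$ and $g_1$ if and only if $r^j$ divides all the $f_{1,\rho}$ and $g_{1,\rho}$. By Lemma~\ref{lem:small} we find quickly all the triples $(d,r,j)$ for which this happens, with $r\neq t$ monic irreducible of degree at most $B$ and $1\leq j\leq B$. There are $O(1)$ of them.

{\bf Step 3.} For each $j$, compute the least common multiple $q_j$ of the corresponding polynomials $r(t^d)$. These are squarefree, so inclusion and exclusion expresses $q_j$ through the greatest common divisors of subfamilies $r_1(t^{d_1}),\dots,r_s(t^{d_s})$. If $e=\gcd(d_1,\dots,d_s)$, such a divisor is $r(t^e)$, where $r=\gcd_i r_i(t^{d_i/e})$. A root $\xi$ of $r$ is determined by the numbers $\xi^{d_i/e}$, because their exponents are coprime. Hence $\deg r\leq\prod\deg r_i=O(1)$, and $r$ is found by Lemma~\ref{lem:small} again.

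{\bf Step 4.} Record the expression $U(t^a)\prod_jq_j$ and the number of its nonzero roots, counted with multiplicity, which is read off from the factors.

\medskip

Each $q_j$ is squarefree and has its roots in $Z_j$. So by \eqref{eq:gcd} every recorded expression divides $\gcd(f,g)$. Now take the lift given by Proposition~\ref{prop:lift}. If $\{\xi^d=c\}$ is one of the sets making up $Z_j$ and $r$ is the minimal polynomial of $c$ over $K$, then $r(t^d)^j$ divides $f_1$ and $g_1$, and $(d,r,j)$ is found in Step 2. For this lift the set of roots of $q_j$ is therefore exactly $Z_j$, and the recorded expression equals $\gcd(f,g)$. It remains to output an expression with the largest number of nonzero roots.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAS} F. Amoroso, N. H. Andriamandratomanana and D. Simon, \emph{Sur une conjecture de Schinzel}, arXiv:2502.10549.

\bibitem{ALS} F. Amoroso, L. Leroux and M. Sombra, \emph{Overdetermined systems of sparse polynomial equations}, Found. Comput. Math. \textbf{15} (2015).

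\bibitem{AMZ} F. Amoroso, D. Masser and U. Zannier, \emph{Bounded height in pencils of finitely generated subgroups}, Duke Math. J. \textbf{166} (2017).

\bibitem{ASZ} F. Amoroso, M. Sombra and U. Zannier, \emph{Unlikely intersections and multiple roots of sparse polynomials}, Math. Z. \textbf{285} (2017).

\bibitem{AV} F. Amoroso and E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. \textbf{150} (2009).

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. (2007).

\bibitem{DP} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{28} (1999).

\bibitem{DVZ} R. Dvornicich, F. Veneziano and U. Zannier, \emph{Classification of rational angles in plane lattices}, Bull. Amer. Math. Soc. \textbf{59} (2022).

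\bibitem{FGS} M. Filaseta, A. Granville and A. Schinzel, \emph{Irreducibility and greatest common divisor algorithms for sparse polynomials}, in Number theory and polynomials, Cambridge Univ. Press, 2008.

\bibitem{H1} P. Habegger, \emph{A Bogomolov property for curves modulo algebraic subgroups}, Bull. Soc. Math. France \textbf{137} (2009).

\bibitem{H2} P. Habegger, \emph{On the bounded height conjecture}, Int. Math. Res. Not. (2009).

\bibitem{LeA} A. K. Lenstra, \emph{Factoring polynomials over algebraic number fields}, in Computer algebra (EUROCAL '83), Springer, 1983.

\bibitem{Le1} H. W. Lenstra, Jr., \emph{Finding small degree factors of lacunary polynomials}, in Number theory in progress, Vol. 1, de Gruyter, 1999.

\bibitem{Le2} H. W. Lenstra, Jr., \emph{On the factorization of lacunary polynomials}, ibid.

\bibitem{OAI} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, github.com/openai/math.

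\bibitem{Pl} D. A. Plaisted, \emph{New NP-hard and NP-complete polynomial and integer divisibility problems}, Theoret. Comput. Sci. \textbf{31} (1984).

\bibitem{S65} A. Schinzel, \emph{On the reducibility of polynomials and in particular of trinomials}, Acta Arith. \textbf{11} (1965).

\bibitem{S00} A. Schinzel, \emph{Polynomials with special regard to reducibility}, with an appendix by U. Zannier, Cambridge Univ. Press, 2000.

\bibitem{S02} A. Schinzel, \emph{On the greatest common divisor of two univariate polynomials, I}, in A panorama of number theory, Cambridge Univ. Press, 2002.

\bibitem{Sk} H. Skoda, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ et applications arithm\'etiques}, in S\'eminaire P. Lelong 1975/76, Lecture Notes in Math. 578, Springer, 1977.

\bibitem{Wa} M. Waldschmidt, \emph{Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables II}, ibid.

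\bibitem{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem{Zi} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. (2) \textbf{65} (2002).

\bibitem{ZPs} \emph{On the Zilber--Pink conjecture for complex semiabelian varieties}, arXiv:2612.22379.

\end{thebibliography}

\end{document}
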